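\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\0{{\bar 0}}
\def\1{{\bar 1}}
\def\la{\lambda}
\def\om{\omega}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\def\cc{\mathfrak c}
\def\dd{\mathfrak d}
\def\g{\mathfrak g}
\def\s{\mathfrak s}
\def\RR{\mathcal R}
\def\OO{\mathcal O}
\def\VV{\mathcal V}
\def\hJ{\hat J}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Strongly prime Jordan superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe strongly prime Jordan superalgebras of arbitrary dimension over any field of characteristic $\neq2$. This class contains all simple unital and all unital primitive superalgebras. In particular, the exceptional variety and the restriction on the characteristic are removed from a theorem of Shestakov and Zelmanov.
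\end{abstract}

\section{Introduction}

The ground field $F$ has characteristic $\neq2$. A superalgebra $J=J_\0+J_\1$ is {\em Jordan} if its Grassmann envelope $G(J)$ is a Jordan algebra. Ideals and subalgebras are assumed to be graded.

Zelmanov \cite{Z83} described the prime nondegenerate Jordan algebras. We prove an analogue of his theorem for superalgebras. The following examples occur in it.

\smallskip
{\bf Example 1.} The superalgebra $H(B,*)$ of symmetric elements of an associative superalgebra $B$ with a superinvolution. This includes the superalgebras $B^{(+)}$.

\smallskip
{\bf Example 2.} The superalgebra of a supersymmetric bilinear form (a {\em superform}).

\smallskip
{\bf Example 3.} The Kaplansky superalgebra $k_3$, the family $D_t$, and the Kac superalgebra $K_{10}$ (see \cite{SZ}).

\smallskip
{\bf Example 4.} A {\em twisted Kantor double} is a Jordan superalgebra $\Gamma\oplus P$ with the following properties: $\Gamma$ is a unital associative commutative subsuperalgebra; $\Gamma\oplus P$ is a $\Gamma$-module; the submodule $P$ is invertible and locally free on an odd generator; $PP\subseteq\Gamma$. For $P=\Gamma v$ this is the Kantor double $Kan(\Gamma)$ of a Jordan bracket.

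\smallskip
{\bf Example 5.} Let $Q=Z\oplus\VV$ be a quaternion (Azumaya) algebra over a commutative algebra $Z$, and put $w\times w'=\frac12[w,w']$ on its pure part $\VV$. Let $P$ be an invertible $Z$-module and $d:P\otimes_ZP\to{\rm Der}\,Q$ a $Z$-linear map. The {\em twisted Cheng--Kac superalgebra} $JCK(Q,P,d)$ has even part $Q^{(+)}$ and odd part $P\oplus\Hom_Z(P,\VV)$, on which $Z$ acts naturally. For $x,y\in P$, $m,m'\in\Hom_Z(P,\VV)$ and $w\in\VV$,
\[
wx:y\mapsto d_{x,y}(w),\quad mw:y\mapsto m(y)\times w,\quad mx=m(x),\quad mm'=0.
\]
The product $P\times P\to Z$ is the unique skew-symmetric one with $(zx)y=z(xy)+d_{x,y}(z)$. If $P=Z$, $Q=M_2(Z)$ and $d$ acts entrywise, this is the superalgebra $JCK(Z,d)$ of \cite{MZ}.

\smallskip
{\bf Example 6.} For a commutative algebra $Z$ with a derivation $d$, let $V_{1/2}(Z,d)=Z+Zx$, where $f\cdot gx=\frac12fgx$ and $fx\cdot gx=f^dg-fg^d$ (see \cite{Z00,CK}). It is not unital.

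\smallskip
In Examples 4 and 5 twisting has a wider meaning than in \cite{SZ}, since $P$ may be any invertible module.

Finite dimensional simple Jordan superalgebras were studied by Kac and Kantor \cite{Kac,Kan} in characteristic zero, and in \cite{RZ,MZ,Z00} in prime characteristic. Over an algebraically closed field of characteristic $\ne3$, those with semisimple even part and nonzero odd part belong to Examples 1--3. In infinite dimension, Cantarini and Kac \cite{CK} classified the linearly compact simple superalgebras and asked for a general classification. Special classes were treated in \cite{KMZ,Zh16,ShZ}.

Shestakov and Zelmanov \cite{SZ} proved that in characteristic zero a simple unital Jordan superalgebra is a known one or lies in a certain proper variety. Their main step concerns primitive superalgebras of finite multiplicative length. We eliminate the variety, allow every characteristic $\ne2$, and replace simplicity and the unit by a much weaker condition.

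The {\em core} of an ideal $\p$ of $J_\0$ is the largest ideal of $J$ whose even part lies in $\p$. We call $J$ {\em strongly prime} if some $\p\ne J_\0$ has zero core and $J_\0/\p$ is prime and nondegenerate. For $J_\1=0$ this is the usual notion. A subalgebra $J\subseteq\tilde J$ is an {\em order} if there is a set $\Sigma\subseteq J_\0$ such that the multiplications by elements of $\Sigma$ are invertible on $\tilde J$ and every element of $\tilde J$ is carried into $J$ by one of them.

\medskip
{\bf Main Theorem.} {\em Let $J$ be a strongly prime Jordan superalgebra with $J_\1\ne0$. Then one of the following holds.
\begin{itemize}
\item[I)] $0\ne H(B',*)\lhd J\subseteq H(B,*)$, where $B$ is a $*$-prime associative superalgebra with a superinvolution and $B'$ is a $*$-stable subalgebra.
\item[II)] Over a field extension $K$ of $F$, $J$ spans the superalgebra of a nondegenerate superform, or a finite dimensional simple superalgebra with semisimple even part, or the unital hull of the latter.
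\item[III)] $J$ is an order in a simple Kantor double $Kan(\Gamma)$.
\item[IV)] $J$ is an order in a simple superalgebra $JCK(Q,Z,d)$.
\item[V)] $J$ lies in the unital hull, over the centroid, of a simple superalgebra $V_{1/2}(Z,d)$, and meets $V_{1/2}(Z,d)$ in an order.
\end{itemize}}

\begin{cor}\label{simple}
A simple unital Jordan superalgebra with nonzero odd part is one of the following: $H(B,*)$ with $B$ $*$-simple; over its center, the superalgebra of a superform or a finite dimensional superalgebra with semisimple even part; a twisted Kantor double; a twisted Cheng--Kac superalgebra. In prime characteristic the module $P$ in the last two cases is free.
\end{cor}

\begin{cor}\label{prim}
{\rm(a)} Every unital superalgebra that is primitive in the sense of \cite{SZ} is strongly prime.

{\rm(b)} Let $J$ be any Jordan superalgebra and $I$ the core of the McCrimmon radical of $J_\0$. Then $J/I$ is a subdirect product of prime nondegenerate Jordan algebras and superalgebras of types {\rm I--V}.
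\end{cor}

We do not list the finite dimensional superalgebras of type II in characteristic 3. Nor do we treat prime superalgebras that are not strongly prime; already for algebras they include Pchelintsev's examples \cite{Pch}.

The proof produces an irreducible quotient $\bar M$ of the odd part, regarded as a bimodule over the even part. If $\dim\bar M>1$, the even part is semisimple. If $\dim\bar M=1$, the superalgebra is recovered from one linear form. Section 3 adapts Zelmanov's arguments with absorbers, spectra and pentad eaters \cite{Z79,Z83,McZ,SZ}. The gradings in Lemma \ref{findim} come from \cite{ShZ,SZ}. Rank one modules and localization are used much as in Zhelyabin's work \cite{Zh16,Zh20}.

\section{Definitions and notation}

Operators act on the right, products of subspaces denote spans, and $J^\sharp$ is $J$ with a unit formally adjoined. We write $R(a)$ for multiplication by $a$ and put
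\[
D(a,b)=R(a)R(b)-(-1)^{\bar a\bar b}R(b)R(a),\qquad \{a,b,c\}=a\big(R(bc)+D(b,c)\big),
\]
and $zU(a)=\{a,z,a\}$. Let $\dd=D(J,J)$ and $\s=R(J)+\dd$. We use the identities
\begin{gather}
\begin{split}R(a)R(b)R(c)&+R(c)R(b)R(a)+R((ac)b)\\&=R(a)R(bc)+R(b)R(ac)+R(c)R(ab)\quad(a,b,c\text{ even}),\end{split}\label{J}\\
D(ab,c)=D(a,bc)+(-1)^{\bar a\bar b}D(b,ac),\label{D}\\
D(xy,z)+D(yz,x)+D(zx,y)=0\quad(x,y,z\text{ odd}),\label{cyc}\\
\{a,b,c\}s=\{a,b,cs\}\pm\{a,bs,c\}\pm\{as,b,c\}\quad(s\in R(J)\cup\dd).\label{L}
\end{gather}

Let $Y$ be a bimodule over a Jordan algebra $A$, and let $\RR$ be the unital algebra generated by $R(A)$. By \eqref{J}, the elements $u$ with $Yu=Y(uA)=0$ form an ideal, the {\em kernel} of $Y$. We call $Y$ {\em faithful} if its kernel is zero. Also by \eqref{J}, $YI+(YI)A$ is a subbimodule for every ideal $I$.

A Jordan algebra is {\em PI} if it satisfies an identity that is nonzero in the free special Jordan algebra $SJ$. Besides standard facts from \cite{Jac}, we need the following results.
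\begin{itemize}
\item[(Z1)] The McCrimmon radical is the intersection of the ideals with prime nondegenerate quotient. Ideals of a nondegenerate algebra are nondegenerate \cite{Z82,Z84}.
\item[(Z2)] A prime nondegenerate algebra is either a central order in an Albert algebra or in the algebra of a form (possibly a field), or a subalgebra of $Q(B)^{(+)}$ containing $H=B$ or $H=H(B,*)$, with $[H,H]\ne0$. Here $Q(B)$ is the Martindale ring of quotients of a prime associative algebra $B$. A prime nondegenerate PI algebra is a central order in a simple algebra which, over its center, is finite dimensional or the algebra of a form \cite{Z83,McZ}.
\item[(Z3)] A nonzero PI ideal of a nondegenerate algebra contains a nonzero central element of the algebra \cite{FGM}.
\item[(Z4)] If $A$ has a nonzero absolute zero divisor, then for each $n$ it has one of rank $n$ (\cite{Z82}; see also \cite[\S4]{SZ}). Such an element $z\neq0$ satisfies $\{zR(a_1)\cdots R(a_n),a_0,z\}=0$ for all $a_i\in A^\sharp$.
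\item[(Z5)] Call $p\in SJ$ a {\em pentad eater} if, for new variables $y_i$, the associative product $y_1y_2y_3y_4p$ is a sum of products of at most three elements of $SJ$. The pentad eaters form a nonzero $T$-ideal \cite{Z83,McZ}.
\end{itemize}

From now on $J$ is strongly prime with respect to $\p$, and $J_\1\ne0$. Clearly $J$ is prime.

\section{The hermitian case}

Let $S$ be the kernel of the map from the free Jordan superalgebra onto the free special one, and $S(J)$ the ideal of its values in $J$. Put $X^{[8]}=(X^2X^2)(X^2X^2)$. If $X\ne0$ is an ideal of a nondegenerate algebra, then $X^{[8]}\supseteq((X^3)^3)^3\ne0$.

\begin{lem}\label{spec}
Let $J'$ be any Jordan superalgebra and let $a\in S(J')^{[8]}$ be even. The prime nondegenerate quotients of $J'_\0$ in which $a\ne0$ satisfy a common polynomial identity.
\end{lem}
\begin{proof}
Let $a$ be a value of $f\in S^{[8]}$. Take the free Jordan superalgebra over an infinite extension $F'$ of $F$ on the variables of $f$ and new even variables $b,h_1,\dots,h_4$. Let $E$ be its polynomial extension in $t$.

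Suppose that $L\subseteq E$ and $\{L,E^\sharp,L\}\subseteq L$. Then $c\mapsto2R(c)$ is a specialization of $L$ on $E^\sharp/L$. Its kernel is $Ab(L)=\{c\in L\mid cE\subseteq L\}$, so $S(L)\subseteq Ab(L)$. Let $L^{(n)}$ consist of the elements sent into $L$ by all words of length $\le n$ in $\s$. By \eqref{L}, a word of length $n$ sends $cc'=\{c,1,c'\}$ to a sum of terms $\{cw,y,c'w'\}$, where $w,w'$ have total length $\le n$. Such a term lies in $L$ if both outer factors do, or if one of them lies in $L^{(1)}$. Hence $L^{(i)}L^{(j)}\subseteq L^{(i+j)}$. Similarly $Ab(L)^2\subseteq L^{(1)}$. Thus $S(L)^{[8]}\subseteq L^{(4)}$.

Choose distinct nonzero $\mu_1,\dots,\mu_N\in F'$ with $N>2\deg f$. Put $u_l=1-\mu_ltb$ and $L_l=EU(u_l)$. Write $1=\sum e_i$, where $e_i$ is a scalar multiple of $\prod_{l\ne i}u_l$. Substitute $z=\sum_{i,j}\{e_i,z,e_j\}$ for each variable of $f$ and expand. Each homogeneous component misses some index $l$, and then all its arguments lie in $L_l$. So $f=\sum f_l$ with $f_l\in L_l^{(4)}$. The finitely many elements $f_lR(h_{i_1})\cdots R(h_{i_j})$, $i_1<\dots<i_j$, $j\geq0$, have the form $zU(u_l)$ with $z$ even. Fix $n\ge3$ with $\deg_tz\le n-2$ for all these $z$.

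Let $\bar A$ be one of the quotients in question. It suffices to show that its elements are algebraic of degree $\le n$ over a field of scalars. By (Z2) we may assume $H\subseteq\bar A\subseteq Q(B)$. Specialize $b,h_i$ in $\bar A$. Some $f_l$ has a nonzero image $c=\sum_{i\le n}c_it^i$. Induction on $j\le4$ gives $ch_1\cdots h_j=p(t)u_l$ with $\deg p<n$. Comparing coefficients, we get
\begin{equation}\label{gpi}
\textstyle\sum_i\mu_l^{n-i}c_i\,r\,b^{n-i}=0\qquad(r\in H_4),
\end{equation}
where $H_j$ is spanned by the products of at most $j$ elements of $H$. Now $[H,B]\subseteq H_2$. Hence $r[h,h']=[h,rh']-[h,r]h'\in H_3$ for $r\in B$, and $B[H,H]B\subseteq H_3+[H_3,B]\subseteq H_4$. So \eqref{gpi} holds on a nonzero ideal of $B$. Take coordinates in a basis of $F'$ over $F$. By Martindale's lemma \cite{Mar}, $1,b,\dots,b^n$ are linearly dependent over the extended centroid.
\end{proof}

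\begin{lem}\label{herm}
If $S(J)=0$, then $J$ is of type {\rm I} or $J_\0$ satisfies a multilinear polynomial identity. If $J$ is simple, then in the first case $J=H(B,*)$ with $B$ $*$-simple.
\end{lem}
\begin{proof}
Write $J=\mathcal S/\mathcal K$, where $\mathcal S$ is a free special Jordan superalgebra inside a free associative superalgebra $\mathcal A$ with the reversal superinvolution. Let $T$ be the ideal of $\mathcal S$ spanned by the values of multilinear pentad eaters. If $T\subseteq\mathcal K$, the second alternative holds. Assume $T\not\subseteq\mathcal K$.

Let $\mathcal S_l$ be spanned by the products of at most $l$ elements of $\mathcal S$, and $\mathcal K_l$ by those with a factor in $\mathcal K$. By multilinearity,
\[
\mathcal S_lT\subseteq\mathcal S_{\max(3,l-1)},\qquad \mathcal K_lT\subseteq\mathcal K_{\max(3,l-1)}.
\]
Symmetric elements of $\mathcal S_3$ lie in $\mathcal S$, and those of $\mathcal K_3$ lie in $\mathcal K$. It follows that $r+r^*\in T$ for every product $r$ of elements of $T$.

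We claim that the ideal $\mathcal I=\bigcup\mathcal K_l$ meets $\mathcal S$ in $\mathcal K$. Otherwise there is an even $z_1\in\mathcal I\cap T$ with image outside $\p$. By (Z1) we can choose $t_j\in T_\0$ so that all $z_{j+1}=z_jt_jz_j$ have images outside $\p$. But for large $j$ the symmetric element $z_j$ lies in $\mathcal K_3$, hence in $\mathcal K$, a contradiction.

Enlarge $\mathcal I$ to a $*$-ideal maximal with the property $\mathcal I\cap\mathcal S=\mathcal K$. Let $B=\mathcal A/\mathcal I$, and let $B'$ be generated by the image of $T$. Every nonzero $*$-ideal of $B$ meets $J$, so $B$ is $*$-prime, and $H(B',*)$ is the image of $T$. If $J$ is simple, then $B'=B$ and every nonzero $*$-ideal contains $J$.
\end{proof}

In Sections 4--9 we assume that $S(J)\ne0$ or that $J_\0$ satisfies a multilinear polynomial identity. In both cases $J_\0/\p$ is PI; in the first this follows from Lemma \ref{spec}.

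\section{An irreducible quotient of the odd part}

Let $K$ be an uncountable algebraically closed field that contains the center of $J_\0/\p$ and satisfies $|K|>\dim_FJ$. By (Z2), $K\otimes_FJ_\0$ maps onto a simple unital $K$-algebra $A_1$, and the kernel meets $J_\0$ in $\p$. Factor $K\otimes_FJ$ by the core of this kernel. We get a $K$-superalgebra $\hJ=A+M$ with $J\subseteq\hJ=KJ$. Let $\m$ be the kernel of $A^\sharp\to A_1$. Then
\begin{equation}\label{core}
\text{no nonzero ideal of $\hJ$ has its even part in $\m$.}
\end{equation}
In particular $MM\not\subseteq\m$. From now on $\dd=D(\hJ,\hJ)$ and $\g=\dd_\0$. Since $|K|>\dim\hJ$, endomorphisms of irreducible $A$-bimodules are scalars.

\begin{lem}\label{sub}
Let $M_1$ be a subbimodule of $M$ and $x,y\in M_1$. On $M/M_1$ the operator $R(xy)$ commutes with $\RR$, and
\[
R((xa)y)=R((xy)a)=R(xy)R(a)\qquad(a\in A).
\]
If $R(xy)$ is surjective on $M/M_1$, then $\RR$ acts commutatively there.
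\end{lem}
\begin{proof}
We have $MD(M_1,M_1)\subseteq M_1$ and $AD(A,M_1)\subseteq M_1$. By \eqref{D}, $D(xy,a)\in D(M_1,M_1)$, which gives the first claim. For $z\in M$ we have $D(xy,z)\in D(A,M_1)$. Applying this derivation to $a$ gives $R((xy)a)=R(a)R(xy)$. For $\partial=D(a,y)$ we have $(x\partial)z=x(z\partial)-(xz)\partial\in M_1$, and $x\partial=(xa)y-(xy)a$. Finally, $R(xy)r=R((xr)y)$ is central for all $r\in\RR$, so $R(xy)[\RR,\RR]=0$.
\end{proof}

The ideal $\n=\{n\in\m\mid n\g\subseteq\m\}$ contains $\m^2$. By \eqref{L}, $M_0=\{\n,M,\n\}$ is a subbimodule.

\begin{lem}\label{M0}
$M_0\ne M$, and the kernel of every nonzero quotient of $M/M_0$ lies in $\m$. In particular, $M=I_\1+M_0$ for every nonzero ideal $I$ of $\hJ$.
\end{lem}
\begin{proof}
By \eqref{L}, $M_0M\subseteq\{\n,M,M\}+\{\n,A,\n\}\subseteq\m$. So $M_0\ne M$. Suppose that the kernel of a quotient of $M/M_0$ is not in $\m$. Then $1=q+n$ with $q$ in this kernel and $n\in\m$. After squaring we may assume $n\in\n$. So every $y=\{q+n,y,q+n\}$ vanishes in the quotient.
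\end{proof}

\begin{lem}\label{fg}
$M/M_0$ is finitely generated or has a one-dimensional quotient.
\end{lem}
\begin{proof}
Choose $x,y\in M$ with $xy\notin\m$, and put $M_1=M_0+x\RR+y\RR$. Suppose that $Y=M/M_1$ is not finitely generated. Let $\gamma$ be the operator $R(xy)$ on $Y$. By Lemma \ref{sub}, $xy$ lies in the kernel of $Y/Y\gamma$. Hence $Y\gamma=Y$, and the image $\bar\RR$ of $\RR$ in ${\rm End}\,Y$ is commutative.

Consider the $r\in\bar\RR$ for which $Yr$ lies in a finitely generated subbimodule. They form an ideal $\mathfrak a$ containing no power of $\gamma$. Since $|K|>\dim\bar\RR$, there is a character $\tau:\bar\RR\to K$ with $\tau(\mathfrak a)=0$ and $\tau(\gamma)\ne0$. Put $\phi(z)=\tau(R(zy))$ for $z\in M$. Lemma \ref{sub}, applied to $M_1+z\RR$, shows that $R((za)y)-R(zy)R(a)\in\mathfrak a$. Thus $\phi(zr)=\phi(z)\tau(r)$ for $r\in\RR$. In particular $\phi(M_0)=0$, while $\phi(x)\ne0$.
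\end{proof}

\begin{lem}\label{nondeg}
A Jordan algebra with a faithful irreducible bimodule $Y$ is nondegenerate.
\end{lem}
\begin{proof}
We first recall why an algebra with generators $b_1,\dots,b_m$ has bounded multiplicative length. Work modulo shorter words. By \eqref{J}, a word $R(a_1)\cdots R(a_l)$ is skew-symmetric in the letters whose positions have the same parity. Inner derivations commute with letters, and
\[
2R(a)R(b)R(c)\equiv D(a,b)R(c)+R(a)D(b,c)+R(b)D(a,c).
\]
So a word is congruent to a combination of products $wD_1\cdots D_j$ with $w$ of length $\le2$. By \eqref{D} each $D_i$ may be taken in the form $D(b_k,\cdot)$. If $j>2m$, some $b_k$ occurs three times and the product is congruent to 0. Hence words of length $\le e=4m+2$ span $\RR$. The reduction preserves the degree in each generator.

Suppose that the lemma fails. Absolute zero divisors of the unital hull span an ideal, so one of them, $z$, acts nontrivially. Then $y=yR(z)r$ for some $y\ne0$ and $r\in\RR$. Take a finitely generated subalgebra containing $z$ and the letters of $r$, and an irreducible quotient of the bimodule that $y$ generates over it. Factor out the kernel. We may thus assume that the algebra $A$ is finitely generated.

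By (Z4) there is $z\ne0$ with $\{X,A^\sharp,z\}=0$, where $X$ is the ideal generated by $z$. By \eqref{L}, $\{X,A^\sharp,X\}=0$, so $X^2=0$. Some $q\in X$ acts nontrivially, and again $y=yR(q)r\neq0$. Include $q$ among the generators. Then $(R(q)r)^{e+1}$ is a combination of words of length $\le e$ and degree $>e$ in $q$. Each has a letter of degree $\ge2$ in $q$, which is zero. So $y=0$, a contradiction.
\end{proof}

\section{The case $\dim\bar M>1$}

In this section $M/M_0$ has no one-dimensional quotient. By Lemma \ref{fg} it has an irreducible quotient $\bar M=M/M_1$. Let $I\subseteq\m$ be its kernel, and $\bar A=A/I$. By Lemma \ref{sub},
\begin{equation}\label{M1}
M_1M_1\subseteq I.
\end{equation}
Let $C\ne0$ be the ideal of $\bar A$ generated by the image of $MM$.

\begin{lem}\label{C}
$\bar A=C\oplus A'$, and $C$ is the direct sum of one or two simple unital algebras with center $K$. Each of them is finite dimensional or the algebra of a form.
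\end{lem}
\begin{proof}
The algebra $\bar A$ is nondegenerate by Lemma \ref{nondeg}. Let $X\subseteq C$ be a nonzero ideal of $\bar A$. It contains a nonzero PI ideal of $\bar A$. This is clear if $A$ is PI. Otherwise $S(\hJ)\ne0$, and by Lemma \ref{M0} and \eqref{M1}, $C$ lies in the image of $S(\hJ)_\0$. Then any nonzero element of $X^{[8]}$ generates a PI ideal, by Lemma \ref{spec} and (Z1).

By (Z3), $X$ contains a central element $z\ne0$. The derivations $D(z,a)$ and $D(z^2,a)$ annihilate $\bar A$, so they act on $\bar M$ as scalars. Let $D(z,a)$ act as $c$. By \eqref{J},
\[
2R(z)R(a)R(z)+R(z^2a)=2R(z)R(za)+R(a)R(z^2).
\]
Commuting once with $R(z)$ and twice with $R(a)$ gives $4c^3=0$. So $R(z)$ is a scalar $\alpha$, and likewise $R(z^2)$ is a scalar $\beta$. The same identity shows that the ideal $(z^2-2\alpha z+2\alpha^2-\beta)\bar A$ annihilates $\bar M$, so it is zero. Thus $z$ is algebraic and not nilpotent, and $X$ contains a nonzero central idempotent.

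With respect to orthogonal central idempotents, $\bar M$ is a single Peirce space. So there are at most two of them. The lemma now follows from (Z2).
\end{proof}

\begin{lem}\label{ann}
No nonzero element of a simple summand $C_1$ of $C$ annihilates $\bar M$.
\end{lem}
\begin{proof}
The unit of $C_1$ acts as $\frac12$ or $1$. In the first case $2R$ is an injective specialization of $C_1$. In the second case $\bar A=C_1$. Put $W=\{u\mid\bar Mu=0\}$. Since $D(W,\bar A)$ annihilates $\bar M$, we have $\bar AD(W,\bar A)\subseteq W$. For $u\in W$, \eqref{J} and \eqref{D} give $R(u^2b)=R(b)R(u^2)=R(u^2)R(b)$. So $R(u^2)$ is a scalar $\beta$, and $u^2-\beta$ lies in the kernel. Hence $W^2\subseteq K$.

If $W^2=0$, then $0={\rm tr}(u\cdot bD(u,b))=\frac12{\rm tr}(bU(u)\cdot b)$ for all $b$. The trace form is nondegenerate, so $U(u)=0$ and $u=0$.

Otherwise $W$ contains $v$ with $v^2=1$. If $bv=0$, then $b=vD(v,b)\in W$. So the Peirce space $\bar A_{1/2}$ of $\frac12(1+v)$ lies in $W$. By simplicity the other two Peirce spaces are the projections of $\bar A_{1/2}^2\subseteq K$. Thus $\bar A=K+W$ and $\dim\bar M=1$, a contradiction.
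\end{proof}

\begin{lem}\label{I0}
$I=0$.
\end{lem}
\begin{proof}
Let $n\in I$ and $x,y,z\in M$. The derivation $D(n,x)$ maps $A$ into $M_1$. Applying it to $yz$, we see that $((yn)x)\bar z$ is symmetric in $y,z$. Let $\delta_{x,y}(n)\in C$ be the image of $nD(x,y)=(nx)y+(ny)x$. The symmetry gives
\begin{equation}\label{LC}
2((yn)x)\bar z=\delta_{x,y}(n)\bar z+\delta_{x,z}(n)\bar y-\delta_{y,z}(n)\bar x.
\end{equation}
Each $\delta_{x,y}:I\to C$ is a bimodule homomorphism, and $\delta_{xa,y}=\delta_{x,ya}$ by \eqref{D}. If $x\in M_1$, then the ideal $\delta_{x,y}(I)$ annihilates $\bar M$, by \eqref{M1} and the symmetry above. So $\delta_{x,y}$ depends only on $\bar x,\bar y$.

Suppose that $f\delta\ne0$, where $f$ is the unit of a summand $C_1$. Choose a linear form $\ell$ on $\Hom_A(I,C_1)$ such that $g(x,y)=\ell(f\delta_{x,y})$ is nonzero. Then $g$ is a symmetric form on $\bar M$ for which all $R(a)$ are self-adjoint, so it is nondegenerate. Given $x,y,z,t$, the density theorem provides $n$ with $\delta(n)=gf$ on all pairs of these four elements. Recall that $R(f)$ is a nonzero scalar. Pairing \eqref{LC} with $\bar t$, we find that $g(x,z)g(y,t)-g(y,z)g(x,t)$ is symmetric in $z,t$. It is also skew, hence zero. So $g$ has rank one and $\dim\bar M=1$, a contradiction. Therefore $\delta=0$.

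By \eqref{L}, $\{M,I,M\}$ is an ideal of $A$. By \eqref{LC} it annihilates $\bar M$, so it lies in $I$. Together with $\delta=0$ this gives $(MI)M\subseteq I$. Hence $D(xn,y)$ maps $M$ into $M_1$. It induces a derivation of $\bar A$ whose values lie in $C$ and annihilate $\bar M$. This derivation preserves the direct summands, so it is zero by Lemma \ref{ann}. That is, $((xn)a)y\in I$. Thus $I+MI+(MI)A$ is an ideal of $\hJ$, and \eqref{core} applies.
\end{proof}

Now $A=C\oplus A'$. Decompose $M$ into Peirce spaces for the units of the summands of $C$. Distinct spaces have zero product, and all but one lie in $M_1$. By \eqref{M1} these annihilate $M$, so they vanish by \eqref{core}. Hence each such unit $f$ acts on all of $M$ as $\frac12$ or $1$. Since $\m=(1-f)A^\sharp$ for one of them, $M_0=0$. So $M$ is finitely generated and has no one-dimensional quotient.

\begin{lem}\label{hull}
The ideal $C+M$ is simple, and $\hJ$ equals either this ideal or its unital hull.
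\end{lem}
\begin{proof}
Suppose that $A'\ne0$. Then $C$ is simple and its unit $f$ acts as $\frac12$. Applying \eqref{cyc} to $f$ gives
\begin{equation}\label{jac}
(xy)z+(yz)x+(zx)y=0.
\end{equation}
Let $a\in A'$. Then $aD(M,M)\subseteq A'\cap C=0$. So $(xa)y=x(ya)$, and $R(a)$ commutes with $D(M,M)$ as well as with $R(C)$. It follows that $t(x,y,z)=((xa)y)z-((xy)z)a$ is alternating. Now \eqref{jac} for $xa,y,z$ gives $2t=0$. So $R(xy)R(a)\in R(C)$ on $M$.

By the Peirce relations $\{M,C,M\}\subseteq A'\cap C=0$. Hence $MM$ is an ideal of $C$ and contains $f$. Therefore $R(a)=R(c)$ for some $c\in C$. This operator commutes with $R(C)$, so it is a scalar. Thus $A'\cong K$ and $\hJ$ is the unital hull of $C+M$.

In both cases the ideals of $C+M$ are ideals of $\hJ$. The nonzero ones contain $M$ by Lemma \ref{M0}.
\end{proof}

\begin{lem}\label{findim}
$\dim\hJ<\infty$. Hence $J$ is of type {\rm II}.
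\end{lem}
\begin{proof}
Since $M$ is finitely generated, it suffices to exclude a summand $Kf+V$ of $C$ with $\dim V=\infty$. The projection of $MM$ to $V$ is $D(V,V)$-invariant, so it is $0$ or $V$. By \eqref{cyc},
\begin{equation}\label{far}
zx=zy=0\ \text{ implies }\ D(xy,z)=0.
\end{equation}

{\em Let $f$ act as $\frac12$.} As $f\{M,V,M\}=0$, the space $f(MM)\ne0$ is an ideal of $Kf+V$. So $MM$ projects onto $V$. Choose mutually orthogonal hyperbolic pairs $p_i,q_i\in V$, $1\le i\le5$. The commuting derivations $D(q_i,p_i)$ are diagonalizable. Their weights on $A$ are $0$ and $\pm\varepsilon_i$. On the Clifford module $M$ all the weights $(\pm\frac12,\dots,\pm\frac12)$ occur, and no others. There are weight vectors $x,y$ with $xy=p_1$. Take $z\ne0$ whose weight has first coordinate $-\frac12$, agrees with that of $x$ in places $2,3$, and agrees with that of $y$ in places $4,5$. Then $zx=zy=0$, but $fD(p_1,z)=\frac12p_1z\ne0$. This contradicts \eqref{far}.

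{\em Let $f$ act as $1$,} so that $A=K+V$. Suppose first that $MM\subseteq K$. Then $AD(M,M)\subseteq K\cap V=0$. For $xM\ne0$, the image $Kx$ of $D(x,x)$ is then a subbimodule, and $y\mapsto yx$ defines a one-dimensional quotient. So $MM$ projects onto $V$.

Choose orthonormal $v_1,\dots,v_4\in V$, and grade $\hJ$ by the commuting involutive automorphisms $U(v_i)$. For an eigenvector $z\ne0$, the conditions $zU(v_i)=z$, $zv_i\ne0$ and $D(v_i,z)=0$ are equivalent. Let $\chi_i$ be the character of $v_i$. Products of two or three distinct $\chi_i$ do not occur in $A$. There are eigenvectors $x,y\in M$ with $xy=v_1$. Each $U(v_j)$, $j>1$, fixes exactly one of them, so we may assume that $U(v_2)$ and $U(v_3)$ fix $y$.

For $z=yv_2\neq0$ we have $zx=0$ and $zy=yD(v_2,y)=0$. By \eqref{far}, $U(v_1)$ fixes $z$. Then $z'=(zv_1)v_3$ is nonzero and is not fixed by $U(v_1)$. But $z'x$ and $z'y$ have characters $\chi_2\chi_3$ and $\chi_1\chi_2\chi_3$, so both vanish. This contradicts \eqref{far}.
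\end{proof}

\section{The case $\dim\bar M=1$}

From now on $M/M_0$ has a one-dimensional quotient. So there are linear forms $\phi\ne0$ on $M$ and $\la$ on $A^\sharp$ with $\phi(ya)=\phi(y)\la(a)$. Extend them by zero to $\hJ^\sharp$. By Lemma \ref{M0},
\begin{equation}\label{phi}
\text{$\phi$ does not vanish on any nonzero ideal of $\hJ$ or of $J$.}
\end{equation}
In particular $\la(A)\ne0$, since $A+MA$ is a nonzero ideal. Fix $x\in M$ with $\phi(x)=1$, and put $\om(a,b)=\la(ab)-\la(a)\la(b)$.

On $G(\hJ^\sharp)$ the forms $\la,\om$ take even values and $\phi$ takes odd values. There $\phi(ab)=\phi(a)\la(b)+\la(a)\phi(b)$, whence
\begin{equation}\label{F1}
\phi(zD(a,b))=\om(z,a)\phi(b)-\om(z,b)\phi(a).
\end{equation}
In $\hJ$ this says that $\phi$ vanishes on $MD(A,A)$ and that, for $a,b\in A$ and $y,y',z\in M$,
\begin{equation}\label{F1'}
\phi(bD(a,y))=\om(b,a)\phi(y),\quad \phi(zD(y,y'))=\om(z,y)\phi(y')+\om(z,y')\phi(y).
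\end{equation}
Applying \eqref{F1} to \eqref{D}, we get
\begin{equation}\label{F2}
\om(z,ab)=\la(a)\om(z,b)+\la(b)\om(z,a)\quad\text{if }\phi(a)=\phi(b)=0.
\end{equation}
So $N=\{a\in A^\sharp\mid\la(a)=0,\ \om(a,A)=0\}$ is an ideal, and $A^\sharp/N=K+V$ is the algebra of a nondegenerate form, with $V=\ker\la/N$. Let $\pi:A^\sharp\to K+V$ be the projection. By \eqref{F2},
\begin{equation}\label{F3}
\pi(yz)\in K\quad\text{for }y,z\in M\cap\ker\phi.
\end{equation}

We shall often use the following remark. If the arguments of a multilinear expression range over subspaces invariant under a Lie superalgebra of derivations, then its values span an invariant subspace.

Let $\Gamma$ be the largest $\dd$-invariant subspace of $\hJ$ on which $\phi$ vanishes.

\begin{lem}\label{Gam}
A $\dd$-invariant subspace of $\hJ$ annihilated by $\phi$ and $\la$ is zero. The space $\Gamma$ is a subalgebra, $\om(\Gamma,\hJ)=0$, $(z\gamma)\gamma'=z(\gamma\gamma')$ for $\gamma,\gamma'\in\Gamma$, and $\hJ D(\Gamma,\hJ)\subseteq\Gamma$.
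\end{lem}
\begin{proof}
By \eqref{F1'}, $\om(\Gamma,\hJ)=0$. So $\la(z\gamma)=\la(z)\la(\gamma)$ and $\phi(z\gamma)=\phi(z)\la(\gamma)$ for $\gamma\in\Gamma$. Hence the largest $\dd$-invariant subspace annihilated by $\phi$ and $\la$ is an ideal. It is zero by \eqref{phi}. Both forms vanish on $(z\gamma)\gamma'-z(\gamma\gamma')$, and $\phi$ vanishes on $\Gamma\Gamma$ and on $\hJ D(\Gamma,\hJ)$. The remark above completes the proof.
\end{proof}

\begin{lem}\label{loc}
Let $Z$ be a subalgebra of $J_\0$ with $R(z)R(z')=R(zz')$ for $z,z'\in Z$, and let $\Sigma=\{z\in Z\mid\la(z)\ne0\}$. If every nonzero ideal of $J$ meets $\Sigma$, then $J$ is an order in the simple unital Jordan superalgebra $\Sigma^{-1}J$. The ring $\Sigma^{-1}Z$ is local.
\end{lem}
\begin{proof}
The form $\la$ is multiplicative on $Z$, which gives the last claim. For $z\in Z$ the derivation $D(z,y)$ annihilates $Z$, so it is $Z$-linear. Since $(y'z)y-(y'y)z=y'D(z,y)$, the product is a differential operator of order $\le1$ over $Z$ in each argument. Therefore it extends to $\Sigma^{-1}J$, together with its multilinear identities. In characteristic $p$ we have $D(z^p,J)=0$, so the denominators may be taken central. Thus $\Sigma^{-1}J$ is Jordan in all cases. The kernel of $J\to\Sigma^{-1}J$ is zero by \eqref{phi}. A nonzero ideal of $\Sigma^{-1}J$ meets $J$, hence meets $\Sigma$.
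\end{proof}

\begin{prop}\label{kan}
If $D(\Gamma\cap J,J)\ne0$, then $J$ is of type {\rm III}. If moreover $J$ is simple and unital, then it is a twisted Kantor double.
\end{prop}
\begin{proof}
In this proof write $\Gamma$ for $\Gamma\cap J$. Put $\Delta=D(\Gamma,J)$ and $\cc=J\Delta$. Elements of $\Delta$ annihilate $\Gamma$, so they are $\Gamma$-linear and $\cc$ is an ideal of $\Gamma$. By Lemma \ref{Gam}, $\la(\cc)\ne0$. For $\partial\in\Delta$ and $\gamma\in\Gamma$,
\begin{equation}\label{K}
y(z\partial)\pm(y\partial)z=(yz)\partial\in\Gamma,\qquad (y\gamma)z=\pm(yz)\gamma+yD(\gamma,z).
\end{equation}
Let $I\ne0$ be an ideal of $J$. Then $\phi(I\cc)\ne0$, so $I\Delta\ne0$ by \eqref{K}. By Lemma \ref{Gam}, $\la$ does not vanish on $I\Delta\subseteq I\cap\Gamma$. So Lemma \ref{loc} applies with $Z=\Gamma_\0$. After localization, $1\in\cc$.

If $J$ is simple and unital, then $1\in\cc$ without localization. Indeed, $J\cc$ is an ideal by \eqref{K}, so $J=J\cc$. Applying $\Delta$ gives $\cc=\cc^2$. Hence $1\in J\q^2$ for a finitely generated ideal $\q\subseteq\cc$ of $\Gamma$. By \eqref{K}, $J=(J\q^2)J\subseteq J\q$. Applying $\Delta$ again gives $\cc=\q=\q^2$. So $\cc$ is generated by an idempotent, which equals 1 because $J=J\cc$.

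Assume now that $1\in\cc$. Locally on ${\rm Spec}\,\Gamma_\0$ there are homogeneous $v$ and $\partial$ with $v\partial$ invertible. By \eqref{K}, the image of $v$ generates $J/\Gamma$, and it does so freely since $\Gamma\partial=0$. Taking $y=z=v$ in \eqref{K} shows that $v$ is odd. So $J=\Gamma\oplus P$ with $P$ invertible. The product $J\times J\to J/\Gamma$ is $\Gamma$-bilinear and odd elements have square zero. Hence $PP\subseteq\Gamma$. Over a local ring $P$ is free.
\end{proof}

\section{The case $D(\Gamma\cap J,J)=0$}

From now on $D(\Gamma\cap J,J)=0$. Then $\dd$ annihilates $\Gamma\cap J$. By Lemma \ref{Gam},
\begin{equation}\label{cent}
\text{every $\gamma\in\Gamma\cap J$ is even and acts on $\hJ$ as the scalar $\la(\gamma)$.}
\end{equation}
The word {\em invariant} will now mean $\g$-invariant. Let $M'$ be the largest invariant subspace of $M\cap\ker\phi$. It is a subbimodule, and $\om(M',M)=0$ by \eqref{F1'}. In view of \eqref{F3}, there is a linear map $u:M'\to V$ with
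\begin{equation}\label{u}
\pi(my)=\phi(y)u(m)\qquad(m\in M',\ y\in M).
\end{equation}

If an even derivation $E$ satisfies $\phi(ME)=0$, then $\la(AE)=0$. So $E$ preserves $\om$ and induces a derivation of $K+V$. Let $\rho(m)$ be the derivation induced by $D(m,x)$. For $\phi(y)=0$ the derivation $D(m,y)$ induces zero. From $aD(m,x)=(am)x+(ax)m$ and $D(ma,x)=D(m,ax)+D(a,mx)$ we obtain
\begin{equation}\label{th}
u(ma)=\la(a)u(m)+\pi(a)\rho(m),\qquad \rho(ma)=\la(a)\rho(m)+D(\pi(a),u(m)).
\end{equation}

Put $c(a,b)=(ab)^2+a^2b^2-(a^2b)b-(b^2a)a$. In a special algebra this equals $\frac14[a,b]^2$.

\begin{lem}\label{hall}
If $\dim V\ge2$, the complete linearization of $D(c(a,b),a)$ vanishes on $G(\hJ)$.
\end{lem}
\begin{proof}
Write $c=c(a,b)$. We first show that $\phi(c)\phi(a)=0$. Adding scalars to $a,b$ does not change $c$, so let $\la(a)=\la(b)=0$. Then $\phi$ vanishes on $a^2,ab,b^2$, and $\phi(c)=-\om(b,a^2)\phi(b)-\om(a,b^2)\phi(a)$. Now $\phi(a)^2=0$, and $\om(b,a^2)\phi(a)=\phi(bD(a^2,a))=0$.

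Differentiate the identity $\phi(c)\phi(a)=0$ along $D(z,z')$. By \eqref{F1} we get $h(z)\phi(z')=h(z')\phi(z)$, where $h(z)=\phi(zD(c,a))$. Take $z=x\otimes\zeta$ and $z'=x\otimes\zeta'$ with new Grassmann generators. This gives $h(x\otimes\zeta)=0$, and then $h=0$.

So each value $\partial$ of the linearization on $J$ maps $J$ into $\Gamma\cap J$. We use \eqref{cent}. If $\partial$ is even, then $M\partial=0$ and $y(a\partial)=(ya)\partial=0$, whence $\partial=0$. If $\partial$ is odd, then $A\partial=0$ and $\la(y\partial)\pi(a)=\pi((ya)\partial)\in K$. Since $\pi(A)$ is a nonzero ideal of the simple algebra $K+V$, again $\partial=0$.
\end{proof}

\begin{lem}\label{ur}
If $\dim V\ge2$ and $m\in M'$, then $u(m)=0$ if and only if $\rho(m)=0$.
\end{lem}
\begin{proof}
Suppose not, and put $\theta=(u,\rho)$. By \eqref{th}, $\theta(M')$ contains some $(v,0)\ne0$. Then it contains all $(v''D(v',v),0)$, and these span $V\oplus0$. Choose orthonormal $v_1,v_2\in V$, then $w\in A$ with $\pi(w)=v_1$, and $m\in M'$ with $\theta(m)=(v_2,0)$. Substitute
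\[
a=w+m\otimes\eta,\qquad b=m\otimes\eta'+x\otimes\varepsilon.
\]
Let $c_0$ and $c_1$ be the coefficients of $\eta'\varepsilon$ and $\eta\eta'\varepsilon$ in $c(a,b)$. Lemma \ref{hall} gives $D(c_1,w)=\pm D(c_0,m)$.

By \eqref{u} and \eqref{th}, the four terms of $c$ contribute $0,\,2v_2,\,-2v_2,\,0$ to $\pi(c_0)$. So $\pi(c_0)=0$, and $\la(xD(c_0,m))=0$.

The first two terms of $c$ contribute $(-2+4)(wm)(mx)$ to $c_1$. The other two contribute multiples of
\[
((wm)x)m,\quad((mx)w)m,\quad((mx)m)w,\quad((wm)m)x.
\]
The first three of these lie in $\ker\theta$ by \eqref{th}. So does the fourth, because applying $D(m,m)$ to $wx$ gives $((wm)m)x=((wx)m)m-((xm)m)w$. Hence $c_1\in M'$ and $u(c_1)=2v_2D(v_1,v_2)=-2v_1$. Therefore $\la(xD(c_1,w))=2$, a contradiction.
\end{proof}

\begin{lem}\label{P}
An invariant subspace of $A\cap N$ is zero. If $m\in M'$ and $mM=0$, then $m=0$.
\end{lem}
\begin{proof}
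For every $\dim V$, $u(m)=0$ implies $\rho(m)=0$, since $\rho=0$ when $\dim V\le1$. Let $I$ be the largest invariant subspace of $A\cap N$, and $M''=\{m\in M'\mid mM\subseteq I\}$. Then $I$ is an ideal of $A$, and $M''$ is a subbimodule by \eqref{th}. Also $IM\subseteq M'$. For $n\in I$ we have $0=\pi(nD(y,x))=u(ny)+\phi(y)u(nx)$, whence $u(IM)=0$. So $IM\subseteq M''$, and $I+M''$ is an ideal of $\hJ$. It is zero by \eqref{phi}.
\end{proof}

\begin{lem}\label{scal}
If $A\cap N=0$ and every $a\in A$ acts on $M$ as $\la(a)$, then $J$ is of type {\rm II}.
\end{lem}
\begin{proof}
Applying \eqref{cyc} to $a$ gives $\om(a,yz)t+\om(a,zt)y+\om(a,ty)z=0$ for $y,z,t\in M$. If $\dim M\ge3$, this forces $MM\subseteq K$. The same holds if $\dim V\ne1$, since $D(A,A)$ annihilates $M$ and hence $MM$. In these cases $\hJ$ is the superalgebra of a superform, which is nondegenerate by \eqref{core}. Otherwise $\dim M=2$ and $\hJ$ is $k_3$ or $D_t$. Here $D_0$ is the unital hull of $k_3$.
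\end{proof}

Let $\mathcal U$ be the universal enveloping algebra of $\g$. Its dual $\OO$ is a commutative algebra under convolution, and $f\in\OO$ is invertible if $f(1)\ne0$. Define $\Phi:M\to\OO$ by $\Phi(y)(w)=\phi(yw)$. Define $\Lambda:A\to\OO$ and $\Pi:A\to\Hom(\mathcal U,K+V)$ in the same way from $\la$ and $\pi$. Since $\g$ acts by derivations, every multilinear relation among $\phi,\la,\pi$ on invariant subspaces holds also for $\Phi,\Lambda,\Pi$. For example, $\Phi(ya)=\Phi(y)\Lambda(a)$. We have $\ker\Phi=M'$. By Lemma \ref{P} the homomorphism $\Pi$ is injective, and we identify $A$ with its image.

\section{The case $\dim V\le1$}

\begin{prop}\label{kap}
If $\dim V\le1$, then $J$ is of type {\rm II} or {\rm V}.
\end{prop}

Here $\rho=0$. By \eqref{F1'}, \eqref{u} and \eqref{th}, the space $(A\cap\OO)+M'$ is $\dd$-invariant. So it lies in $\Gamma$. If $V=0$, then $A\subseteq\Gamma$, and \eqref{cent} and Lemma \ref{scal} finish the proof.

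Let $\dim V=1$. Then $K+V=K\oplus K$, $\pi=(\pi_1,\pi_2)$, $\la=\frac12(\pi_1+\pi_2)$, and $A\subseteq\OO\oplus\OO$ is associative. Put $\m_i=\ker\pi_i\subseteq A^\sharp$. By \eqref{cent}, $M'\cap J=0$. So every multilinear Jordan expression with values in $M'$ vanishes on $J$, and hence on $\hJ$. In particular $D(A,A)=0$. Put $\delta_i(a)=\pi_i(aD(x,x))$.

\begin{lem}\label{rank1}
For $a\in A^\sharp$ and $y,z\in M$,
\[
\pi_i(aD(y,z))=\phi(y)\phi(z)\delta_i(a),\qquad \om(ya,z)=\la(a)\om(y,z)+\tfrac12\la(aD(y,z)).
\]
\end{lem}
\begin{proof}
Let $X_i=\{a\in\ker\la\mid\pi_i(aD(M,M))=0\}$. It contains $\ker\la\cap(K+\m_i^2)$, so $\ker\la=X_1+X_2$ by the Chinese remainder theorem. For $a,b\in X_i$ we have $\pi_i((xa)(xb))=-\pi_i(((xb)a)x)$. The left side is skew in $a,b$ and the right side is symmetric. By \eqref{F3} it follows that $\om(xa,xb)=0$.

Let $a\in X_i$, $\phi(y)=0$ and $E=D(y,y)$. Then $\phi(ME)=0$, so $\pi(AE)=0$ and $X_iE\subseteq X_i$. Pair the equality $2((xa)y)y=(xE)a+x(aE)$ with $xa$. By \eqref{F2} we get $-2\om(xa,y)^2=0$. Together with \eqref{F2} this shows that $\om(ya,z)=\phi(y)\phi(z)\om(xa,x)$ for all $a\in\ker\la$ and $y,z\in M$.

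This gives the second formula, and also the sum over $i$ of the first. The two summands vanish on the comaximal ideals $\m_1^2$ and $\m_2^2$ respectively, so they separate.
\end{proof}

\begin{lem}
$\delta_1=0$ or $\delta_2=0$.
\end{lem}
\begin{proof}
By Lemma \ref{rank1}, the multilinear expression $y(aD(zb,z'))-(y(aD(z,z')))b$ takes values in $M'$. So it vanishes. Let $\delta_1\ne0$, and choose $a\in\m_2^3$ with $\delta_1(a)=1$. The elements $c=aD(x,x)$ and $c'=aD(xb,x)$ lie in $\m_2^2$, and $xc'=(xc)b$. Hence
\[
0=\delta_2(c')=2\pi_2(((xc)b)x)=\pi_2\big(bD(xc,x)+cD(xb,x)\big)=\tfrac12\delta_2(b).\qedhere
\]
\end{proof}

\begin{lem}
If $\delta_1\ne0$, then $\pi_2(MM)=0$.
\end{lem}
\begin{proof}
Let $\phi(y)=\phi(z)=0$ and $E=D(x,y)$. By Lemma \ref{rank1}, $\pi_1$ annihilates the images of $E$ and $D(x,z)$. So it annihilates the image of their commutator $D(xE,z)+D(x,zE)$. This gives $0=\phi(zE)=\om(z,y)$. By \eqref{F3}, the form $\beta(y,z)=\pi_2(yz)$ vanishes on $\ker\phi$.

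Since $\delta_2=0$, the form $\beta$ is $\g$-invariant and $\beta(xa,x)=0$. Take $a\in\ker\la$ with $\delta_1(a)\ne0$. The radical of $\beta$ contains $xa$, and hence contains $(xa)D(x,x)$. On this element $\phi$ takes the value $\frac12\delta_1(a)\ne0$. So $\beta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kap}]
If $\delta_1=\delta_2=0$, then $A\cap N$ is invariant, hence zero. So $A$ is spanned by orthogonal idempotents and $A\g=0$. The diagonalizable operator $R(a)-\la(a)$ maps $M$ into $M'$. It annihilates $M'$ by \eqref{th} and Lemma \ref{P}. So it is zero, and Lemma \ref{scal} applies.

Let $\delta_1\ne0$. Then $A\subseteq\OO\oplus K$ and $MM\subseteq\OO\oplus0$. As $\Lambda(M'M)=0$, we get $M'M=0$ and $M'=0$. Regard $Z=J_\0\cap\m_2$ and $J_\1$ as subspaces of $\OO$. Then $f\cdot y=\frac12fy$ for $f\in Z$. By Lemma \ref{rank1}, $fD(y,z)$ is $Z$-bilinear in $y,z$, and
\begin{equation}\label{wr}
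(fy)\cdot z=f(y\cdot z)+fD(y,z).
\end{equation}

Let $\tilde Z\subseteq\OO$ be the localization of $Z$ at $Z\setminus\m_1$. Choose $x_0\in J_\1$ and $a\in J_\0$ with $\pi_1(a^d)\ne0$, where $d=D(x_0,x_0)$. By Lemma \ref{rank1}, $a^dy=(aD(x_0,y))x_0$. So $J_\1\subseteq\tilde Zx_0$, and $D(fx_0,gx_0)$ acts on $Z$ as $fgd$. A skew product satisfying \eqref{wr} is unique, because the difference of two such products is bilinear and skew on a module of rank one. Hence $Z+J_\1$ is an order in $V_{1/2}(\tilde Z,d)$. By Lemma \ref{P} the local ring $\tilde Z$ has no nonzero proper $d$-invariant ideals, so this superalgebra is simple.

Finally, let $b=(b_1,b_2)\in J_\0$. Then $b_1\in\tilde Z$ because $bZ\subseteq Z$, and $b_1+b_2\in\tilde Z$ because $x_0b\in J_\1$. So $b_2\in\tilde Z\cap K$ lies in the centroid $\ker d$. Let $e$ be the unit of $\tilde Z$. The map $b\mapsto b_1+b_2(1-e)$ embeds $J$ in the unital hull.
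\end{proof}

\section{The case $\dim V\ge2$}

\begin{prop}\label{ck}
If $\dim V\ge2$, then $J$ is of type {\rm II} or {\rm IV}. If moreover $J$ is simple and unital, then it is of type {\rm II} or is a twisted Cheng--Kac superalgebra.
\end{prop}

Let $X$ be the span of the associators of $A$. Then $\Lambda(X)=0$ and $\pi(X)=V$, so $XM\subseteq M'$. On the invariant subspace $\{m\in M'\mid mX=0\}$ we have $\rho=0$ by \eqref{th}. Lemmas \ref{ur} and \ref{P} show that
\begin{equation}\label{mX}
m\in M',\ mX=0\ \text{ imply }\ m=0.
\end{equation}

Suppose that $M'=0$. Then $XE=0$ for $E\in D(M,M)$. For $a\in A$ and $w,w'\in X$ we get $(aE,w,w')=(a,w,w')E=0$, so $\pi(aE)\in K$. Applied to $aw$, this gives $\pi(aE)\pi(w)\in K$, so $\pi(aE)=0$. Hence $A\cap N=0$ and $\Lambda=\la$. Now Lemma \ref{scal} applies.

So let $M'\ne0$. Put
\[
Z=J_\0\cap\OO,\quad \VV=J_\0\cap\ker\Lambda,\quad W=J\cap M',\quad P=J_\1/W\subseteq\OO.
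\]
Then $Z$ is central in $J_\0$, $Z\VV\subseteq\VV$, $\VV^2\subseteq Z$ and $\VV J_\1\subseteq W$. By \eqref{mX}, $W\ne0$. For $m\in W$, $y\in J_\1$, $a\in J_\0$, $z\in Z$ and $w,w'\in\VV$, formulas \eqref{u} and \eqref{th} give
\begin{gather}
WW=0,\quad my\in\VV,\quad m(ya)=\Lambda(a)(my),\quad (mz)y=z(my),\label{W}\\
((mw)w')y=(ww')(my)-((my)w')w.\label{bac}
\end{gather}
They also show that the maps $\psi(y)=(my)a-m(ya)$ take values in $Z$ and satisfy
\begin{equation}\label{psi}
\psi(y)\Phi(y')=\psi(y')\Phi(y),\qquad \psi(yb)=\Lambda(b)\psi(y)\quad(b\in J_\0).
\end{equation}
Let $\cc$ be the span of all $\psi(y)$. It is an ideal of $Z$, invariant under $D(J,J)_\0$. Put $\Sigma=\{z\in Z\mid\la(z)\ne0\}$. We have $\la(\psi(y))=\phi(y)\om(u(m),a)$, and $u(W)\ne0$ by Lemma \ref{P}. So by \eqref{phi} every nonzero ideal of $J$ meets $\cc\cap\Sigma$.

\begin{lem}\label{mod}
$J$ is a $Z$-module and the operators $R(J_\0)$ are $Z$-linear. For $a\in Z+\VV$ the element $aD(y,y')$ is $Z$-bilinear in $y,y'\in J_\1$, and
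\begin{equation}\label{zy}
(zy)y'=z(yy')+\tfrac12zD(y,y')\qquad(z\in Z).
\end{equation}
\end{lem}
\begin{proof}
Suppose that an operator $T$ on $J_\1$ commutes with $R(\VV)$, maps $J_\1$ into $W$ and annihilates $W$. Then $(J_\1T)\VV=0$, so $T=0$ by \eqref{mX}. This applies to the derivation $T=D(z,a)$, since it annihilates $J_\0$ and $(mT)y=-m(yT)=0$. It then applies to $T=R(z)R(z')-R(zz')$ by \eqref{W}. This proves the first claim.

By \eqref{W}, $wD(y,y')=(wy)y'+(wy')y$ is bilinear for $w\in\VV$. For any derivation $E$ we have $(zE)w=(zw)E-z(wE)$, and $\VV^2$ meets $\Sigma$. So $zD(y,y')$ is bilinear too.

Put $\beta(y,y')=yD(z,y')=(zy)y'-z(yy')$. It is $Z$-linear in $y$, and $\beta(y,y')+\beta(y',y)=zD(y,y')$. So it is bilinear. By \eqref{W} it is defined on $P$. By \eqref{psi} its skew part is annihilated by $\cc$, hence is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ck}]
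By Lemma \ref{loc} we may replace $J$ by the simple superalgebra $\Sigma^{-1}J$, and $Z,\VV,W$ by their localizations. All the relations above persist, and $1\in\cc$.

If $J$ is already simple and unital, we do not localize. By \eqref{W} and \eqref{zy}, $\cc J+W+WJ_\1$ is a nonzero ideal. So $1\in\cc J_\0+\VV$. Applying $\Lambda$ and \eqref{psi}, we again get $1\in\cc$.

By \eqref{psi}, the module $P$ is now invertible and $\Lambda(J_\0)\subseteq Z$. Hence $J_\0=Z\oplus\VV$ and $(WJ_\1)\VV=Z$. Then \eqref{bac} gives $WJ_\1=\VV$. In view of Lemma \ref{P}, the product yields isomorphisms $W\otimes_ZP\cong\VV$ and $W\cong\Hom_Z(P,\VV)$.

Define a bilinear product on $\VV$ by $(my)\times w=(mw)y=wD(m,y)$. The derivation $D(m,y)$ annihilates $Z$, so $(v\times w)w=0$. By \eqref{bac},
\begin{equation}\label{cross}
(v\times w)\times w'=(ww')v-(vw')w.
\end{equation}
In particular $(v\times v)\times\VV=0$, so $v\times v=0$ by \eqref{mX}. These identities say that the product $vw+v\times w$ makes $Q=Z\oplus\VV$ an associative algebra with $Q^{(+)}=J_\0$.

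Choose a splitting $J_\1=P\oplus W$ of $Z$-modules. For $y,y'\in P$ let $d_{y,y'}$ be the restriction of $\frac12D(y,y')$ to $J_\0$. It is a derivation of $Q$ and is bilinear in $y,y'$. Every bilinear map on the invertible module $P$ is symmetric. So $(wy)y'=d_{y,y'}(w)$. The $\VV$-component of $yy'$ is bilinear by \eqref{zy} and skew, so it is zero. We have obtained all the products of Example 5.

It remains to check that $Q$ is a quaternion algebra. The products show that $\q J$ is an ideal for every $d$-invariant ideal $\q$ of $Z$. So $\q$ is $0$ or $Z$. Apply this to the ideal spanned by the elements $[w_1w_2w_3]=(w_1\times w_2)w_3$. It is nonzero, because $(v\times w)^2=(vw)^2-v^2w^2$ and $\dim V\ge2$. So locally some $[w_1w_2w_3]$ is invertible. Expanding $(w_1\times w_2)\times(w_3\times w)$ in two ways by \eqref{cross} gives
\[
[w_1w_2w_3]w=[ww_2w_3]w_1+[w_1ww_3]w_2+[w_1w_2w]w_3.
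\]
Thus $\VV$ is locally free of rank 3 with a nonsingular form, as required.
\end{proof}

\medskip
{\bf Proof of the Main Theorem.} By Lemma \ref{herm}, either $J$ is of type I or the assumption of Sections 4--9 holds. If $M/M_0$ has no one-dimensional quotient, apply Lemma \ref{findim}. Otherwise apply Propositions \ref{kan}, \ref{kap} and \ref{ck}.\hfill$\Box$

\medskip
{\bf Proof of Corollary \ref{simple}.} Take for $F$ the center of $J$, and for $\p$ a maximal ideal of $J_\0$. The quotient $J_\0/\p$ is simple and unital, hence nondegenerate. So $J$ is strongly prime, and $\hJ=K\otimes_FJ$. The case of Proposition \ref{kap} leading to type V cannot occur, since there $Z+J_\1$ is a nonzero ideal not containing 1. A form of the superalgebra of a superform is again of this kind. The list now follows from Lemma \ref{herm} and Propositions \ref{kan} and \ref{ck}. In characteristic $p$, the element $s^p$ is central for every $s\in\Sigma$. So $s$ is invertible, $J=\Sigma^{-1}J$, and $P$ is free.\hfill$\Box$

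\medskip
{\bf Proof of Corollary \ref{prim}.} (a) Let $L\ne J$ be an inner ideal with $L+I=J$ for all ideals $I\ne0$. Embed $L_\0$ in a maximal inner ideal of $J_\0$, and let $\p$ be the largest ideal inside the latter. Then $J_\0/\p$ is primitive, hence prime and nondegenerate \cite{Z79}. The core of $\p$ is zero by the choice of $L$.

(b) By (Z1), $I$ is the intersection of the cores of the ideals $\p$ with $J_\0/\p$ prime and nondegenerate. The quotient by each core is strongly prime.\hfill$\Box$

\begin{thebibliography}{99}
\bibitem{CK} Cantarini, N., Kac, V. G.: Classification of linearly compact simple Jordan and generalized Poisson superalgebras. J. Algebra 313 (2007), 100--124.
\bibitem{FGM} Fern\'andez L\'opez, A., Garc\'ia Rus, E., Montaner, F.: Goldie theory for Jordan algebras. J. Algebra 248 (2002), 397--471.
\bibitem{Jac} Jacobson, N.: {\em Structure and representations of Jordan algebras.} Amer. Math. Soc., Providence, 1968.
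\bibitem{Kac} Kac, V. G.: Classification of simple $\mathbf Z$-graded Lie superalgebras and simple Jordan superalgebras. Comm. Algebra 5 (1977), 1375--1400.
\bibitem{KMZ} Kac, V. G., Mart\'inez, C., Zelmanov, E.: Graded simple Jordan superalgebras of growth one. Mem. Amer. Math. Soc. 150 (2001), no. 711.
\bibitem{Kan} Kantor, I. L.: Jordan and Lie superalgebras determined by a Poisson algebra. Amer. Math. Soc. Transl. Ser. 2, 151 (1992), 55--80.
\bibitem{Mar} Martindale, W. S.: Prime rings satisfying a generalized polynomial identity. J. Algebra 12 (1969), 576--584.
\bibitem{MZ} Mart\'inez, C., Zelmanov, E.: Simple finite-dimensional Jordan superalgebras of prime characteristic. J. Algebra 236 (2001), 575--629.
\bibitem{McZ} McCrimmon, K., Zelmanov, E.: The structure of strongly prime quadratic Jordan algebras. Adv. Math. 69 (1988), 133--222.
\bibitem{Pch} Pchelintsev, S. V.: Prime algebras and absolute zero divisors. Math. USSR-Izv. 28 (1987), 79--98.
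\bibitem{RZ} Racine, M. L., Zelmanov, E. I.: Simple Jordan superalgebras with semisimple even part. J. Algebra 270 (2003), 374--444.
\bibitem{ShZ} Shestakov, I., Zelmanov, E.: Simple Jordan superalgebras with the even parts of Clifford type. arXiv:2503.08164.
\bibitem{SZ} Shestakov, I., Zelmanov, E.: Simple unital Jordan superalgebras. arXiv:2606.08354.
\bibitem{Z79} Zelmanov, E. I.: On prime Jordan algebras. Algebra i Logika 18 (1979), 162--175.
\bibitem{Z82} Zelmanov, E. I.: Absolute zero divisors and algebraic Jordan algebras. Sibirsk. Mat. Zh. 23 (1982), no. 6, 100--116.
\bibitem{Z83} Zelmanov, E. I.: On prime Jordan algebras II. Sibirsk. Mat. Zh. 24 (1983), no. 1, 89--104.
\bibitem{Z84} Zelmanov, E. I.: Characterization of the McCrimmon radical. Sibirsk. Mat. Zh. 25 (1984), no. 5, 190--192.
\bibitem{Z00} Zelmanov, E.: Semisimple finite-dimensional Jordan superalgebras. In: {\em Lie algebras, rings and related topics}, Springer, 2000, 227--243.
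\bibitem{Zh16} Zhelyabin, V. N.: Simple Jordan superalgebras with associative nil-semisimple even part. Sibirsk. Mat. Zh. 57 (2016), 1262--1279.
\bibitem{Zh20} Zhelyabin, V. N.: Embedding of Jordan superalgebras into the superalgebras of Jordan brackets. Siberian Math. J. 61 (2020).
\end{thebibliography}
\end{document}
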